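\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem*{setup}{Setup (S)}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{ques}{Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dc}{\mathrm{d}^{\mathrm{c}}}
\newcommand{\ddc}{\mathrm{dd}^{\mathrm{c}}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\om}{\omega}
\newcommand{\vph}{\varphi}
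\newcommand{\vep}{\varepsilon}
\newcommand{\w}{\wedge}
\newcommand{\BB}{\mathbb{B}}

\title{The Chern--Ricci flow on elliptic surfaces with singular fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tosatti and Weinkove conjectured that, on a minimal K\"ahler surface of Kodaira dimension one, the normalized Chern--Ricci flow starting at a Gauduchon metric has bounded diameter and converges in the Gromov--Hausdorff sense to the base of the elliptic fibration. We prove this conjecture and determine the limit for every hermitian initial metric.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $(X,\om_0)$ be a compact hermitian manifold. The \emph{normalized Chern--Ricci flow} starting at $\om_0$ is the family of hermitian metrics solving
\begin{equation}\label{eq:flow}\tag{CRF}
\partial_t\om_t=-\Ric(\om_t)-\om_t ,
\end{equation}
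where $\Ric(\om)=-\ddc\log\det\om$ is the Chern--Ricci form. It exists for all $t\ge0$ when $K_X$ is nef \cite{TW15,TWY15}. If $\om'(s)$ denotes the unnormalized flow, then $\om_t=e^{-t}\om'(e^t-1)$, so $\om_t$ and $\om'(s)/s$ have the same limits.

\smallskip

The flow is expected to contract a minimal surface of non-negative Kodaira dimension onto its canonical model. In Kodaira dimension zero this follows from a theorem of Gill \cite{Gill11}. Tosatti--Weinkove--Yang \cite{TWY15} proved it for Gauduchon initial metrics on non-K\"ahler elliptic surfaces, which are finite quotients of elliptic bundles; Angella--Tosatti \cite{AT23} later refined the convergence. For surfaces of general type it was recently proved by Sun \cite{Sun26b}, following his partial result in all dimensions \cite{Sun26a}.

\smallskip

This leaves the K\"ahler surfaces of Kodaira dimension one. Their elliptic fibration $f:X\to\Sigma$ usually has singular fibres, and the volume tends to zero along the flow. When $\om_0$ is K\"ahler, Song--Tian \cite{ST07} identified the limit as a twisted K\"ahler--Einstein metric on $\Sigma$, and Song--Tian--Zhang \cite{STZ19} proved Gromov--Hausdorff convergence. When $\om_0$ is not closed, the Ricci flow techniques and the parabolic Schwarz lemma used in the K\"ahler case are unavailable. Tosatti and Weinkove conjectured that the following question has a positive answer \cite[Conjecture 4.4]{TW22}.

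\begin{ques}
Suppose that $\om_0$ is a Gauduchon metric on a minimal K\"ahler surface of Kodaira dimension one. Is the diameter of $\om_t$ bounded, and does $(X,\om_t)$ converge in the Gromov--Hausdorff sense to the completion of the Song--Tian metric?
\end{ques}

We answer both parts affirmatively, and we also treat initial metrics which are not Gauduchon.

\begin{setup}
Let $X$ be a minimal compact K\"ahler surface of Kodaira dimension one, with elliptic fibration $f:X\to\Sigma$.
\begin{itemize}
\item $P\subset\Sigma$ is a non-empty finite set containing the critical values of $f$. We put $\Sigma^\circ=\Sigma\setminus P$, $X^\circ=f^{-1}(\Sigma^\circ)$ and $X_y=f^{-1}(y)$.
\item $\om_0$ is an arbitrary hermitian metric on $X$, and $A(y)=\int_{X_y}\om_0$ for $y\in\Sigma^\circ$.
\item $\om_t$ solves \eqref{eq:flow}. Its distance function is $d_t$ and its open balls are $\BB_t(x,r)$.
\end{itemize}
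\end{setup}

The first result holds on all of $X$, including the singular fibres.

\begin{bigthm}[cf. Theorem \ref{thm:balls} and Proposition \ref{prop:check}]\label{thm:A}
In Setup (S), for every $q>4$ there is a constant $C$ such that, for all $t\geq0$, $x\in X$ and $0<r\le1$,
\[
\diam(X,d_t)\le C
\qquad\text{and}\qquad
\frac{\Vol_{\om_t}\BB_t(x,r)}{\Vol_{\om_t}X}\ \ge\ C^{-1}r^q .
\]
\end{bigthm}

The second result describes the limit. Here $\om_{\rm WP}$ is the Weil--Petersson form of the fibration.

\begin{bigthm}\label{thm:B}
In Setup (S), there is a K\"ahler metric $\om_\Sigma$ on $\Sigma^\circ$ which satisfies
\begin{equation}\label{eq:tKE}\tag{tKE}
\Ric(\om_\Sigma)=-\om_\Sigma+\om_{\rm WP}+\ddc\log A
\end{equation}
and has the following properties:
\begin{enumerate}
\item its metric completion $(\Sigma,d_\Sigma)$ is homeomorphic to $\Sigma$;
\item $\om_t\to f^*\om_\Sigma$ uniformly on compact subsets of $X^\circ$;
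\item $\sup_{x,x'\in X}\big|d_t(x,x')-d_\Sigma(f(x),f(x'))\big|\to0$ as $t\to\infty$. In particular $(X,d_t)\to(\Sigma,d_\Sigma)$ in the Gromov--Hausdorff sense.
\end{enumerate}
If $\om_0$ is Gauduchon, then $A$ is constant and $\om_\Sigma$ is the Song--Tian metric.
\end{bigthm}

Together with \cite{Gill11,TWY15,Sun26b}, this determines the Gromov--Hausdorff limit of the flow from any Gauduchon metric on any minimal surface of non-negative Kodaira dimension. We do not address the higher order and curvature estimates of \cite[Conjecture 4.3]{TW22}.

\smallskip

The proof of Theorem \ref{thm:A} rests on an idea from Pan's work on singular Gauduchon metrics \cite{Pan22}. To bound Gauduchon factors in a degenerating family, Pan tests the adjoint equation $\ddc(\rho\,\om^{n-1})=0$ against functions of $\rho$. All torsion terms then combine into a single term, controlled by a constant $B$ with $|\ddc\om^{n-1}|\le B\om^n$. In our situation both $\ddc\om_t$ and $\om_t^2$ are $O(e^{-t})$, and $\om_t^2$ has exactly this order. So $B$ stays bounded while the surface collapses. We apply Pan's identity to Gauduchon factors with a source term, and let the source concentrate at a point.

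The passage from such kernel estimates to volumes of balls follows the K\"ahler theory of Guo--Phong--Song--Sturm \cite{GPSS24}, including their use of auxiliary Monge--Amp\`ere equations. The closest hermitian precedent is \cite{Sun26b}, which estimates Green functions and torsion on surfaces of general type, where the volume does not collapse.

Theorem \ref{thm:A} shows that the neighbourhoods of singular fibres are uniformly small. Away from them, we replace the Schwarz lemma by the parabolic version \cite{Wang13} of Savin's small perturbation theorem \cite{Savin07}, after stretching the fibres as in \cite{GTZ13,AT23}. Savin's theorem was used for collapsing Calabi--Yau metrics by Li \cite{Li22}.

\smallskip

Section \ref{sec:prelim} constructs $\om_\Sigma$ and bounds the volume form of $\om_t$. Section \ref{sec:balls} proves Theorem \ref{thm:A}, and Section \ref{sec:limit} proves Theorem \ref{thm:B}.

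\section{Preliminaries}\label{sec:prelim}

We use $\dc=\frac{\ii}{2}(\bar\partial-\partial)$, so that $\ddc=\ii\partial\bar\partial$. For a hermitian metric $\om$ we write $\Delta_\om v=\tr_\om\ddc v$ and $|\dd v|^2_\om=\tr_\om(\dd v\w\dc v)$. Functions and forms on $\Sigma$ are identified with their pull-backs to $X$. The letters $c,C$ denote positive constants independent of $t$.

\subsection{The scalar equation}
By the canonical bundle formula \cite[V.12]{BHPV}, some power $K_X^m$ is the pull-back of an ample line bundle on $\Sigma$. Hence there are a K\"ahler form $\chi$ on $\Sigma$ and a smooth volume form $\Omega$ on $X$ with $\ddc\log\Omega=\chi$. The flow is given by
\begin{equation}\label{eq:scalar}
\om_t=\hat\om_t+\ddc\vph,\qquad
\dot\vph+\vph=\log\frac{e^t\om_t^2}{\Omega},\qquad \vph(0)=0,
\end{equation}
where $\hat\om_t=e^{-t}\om_0+(1-e^{-t})\chi$. In particular
\begin{equation}\label{eq:torsion}
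\dc\om_t=e^{-t}\dc\om_0,\qquad \ddc\om_t=e^{-t}\ddc\om_0 .
\end{equation}
We also fix a K\"ahler form $\om_K\le\om_0$ on $X$.

\subsection{The metric on the base}
Over a disc $D\subset\Sigma^\circ$ with coordinate $w$, the fibration has the form
\begin{equation}\label{eq:local}
f^{-1}(D)\simeq(D\times\mathbb C)/(\mathbb Z+\tau(w)\mathbb Z),
\end{equation}
with $\tau$ holomorphic and $\Imag\tau>0$. We denote the coordinate on $\mathbb C$ by $z$. On $D$ one has $\om_{\rm WP}=-\ddc\log\Imag\tau$.

All fibres have the same $\om_K$-area, so $c\le A\le C$. If $\om_0$ is Gauduchon, then $f_*\om_0$ is a harmonic distribution on $\Sigma$, and $A$ is constant. Define a smooth function $F$ on $\Sigma^\circ$ by
\[
f_*\Omega=2AF\chi .
\]
The next lemma is essentially in \cite{ST07}. We include a short proof.

\begin{lem}\label{lem:F}
There is $p>1$ such that $F\in L^p(\Sigma)$. Moreover $F\ge c$, and $F\le C|w|^{-2/p}$ near each point of $P$, where $w$ is a coordinate centred at that point.
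\end{lem}

\begin{proof}
The lower bound follows from $\Omega\ge c\,\chi\w\om_0$. The function $J=\chi\w\om_K/\Omega$ is locally comparable to a sum of squared moduli of holomorphic functions, not all zero. So $J^{1-p}$ is integrable for some $p>1$. Since $F(y)\le C\int_{X_y}J^{-1}\om_K$, H\"older's inequality on the fibres gives
\[
\int_\Sigma F^p\chi\le C\int_XJ^{-p}\chi\w\om_K=C\int_XJ^{1-p}\Omega<\infty .
\]

Let $s$ be a nowhere vanishing holomorphic section of $K_X^m$ over a neighbourhood of the fibre $\{w=0\}$. For small $w_0\neq0$, use \eqref{eq:local} on $D=\{|w-w_0|<|w_0|\}$. There $s=h(w)(\dd w\w\dd z)^m$ with $h$ holomorphic. Thus $F$ is comparable to $|h|^{2/m}\Imag\tau$, with constants independent of $w_0$. Apply the mean value inequality to $|h|^{2/m}$ and Harnack's inequality to $\Imag\tau$. They show that $F(w_0)$ is at most $C$ times the average of $F$ on $\{|w-w_0|<|w_0|/2\}$. By H\"older's inequality this average is at most $C|w_0|^{-2/p}$.
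\end{proof}

As $F\in L^p$, there is a unique continuous function $\vph_\infty$ on $\Sigma$, smooth on $\Sigma^\circ$, such that
\begin{equation}\label{eq:base}
\om_\Sigma:=\chi+\ddc\vph_\infty=Fe^{\vph_\infty}\chi
\end{equation}
(see \cite{ST07}). Multiplying $F$ by a constant only shifts $\vph_\infty$. So when $A$ is constant, $\om_\Sigma$ is the metric of Song and Tian.

By Lemma \ref{lem:F} we have $\om_\Sigma\ge c\chi$. Also, the punctured disc $\{0<|w|\le r\}$ around a point of $P$ has diameter $O(r^{1-1/p})$, and its boundary circle has length $O(r^{1-1/p})$. Therefore the completion of $(\Sigma^\circ,\om_\Sigma)$ is obtained by adding back the points of $P$, and it has the usual topology. This is Theorem \ref{thm:B}(i).

There is a smooth function $\psi$ on $X^\circ$ such that the form
\[
\eta:=\om_0-\chi+\ddc\psi
\]
restricts on each $X_y$ to the flat metric of area $A(y)$. It is found by solving a Poisson equation on each fibre, with the normalization $\int_{X_y}\psi\,\om_0=0$. In the coordinates \eqref{eq:local}, the density of $\chi\w\eta$ depends only on $w$. Hence $\log(\Omega/\chi\w\eta)$ is harmonic on each fibre, and so constant on it. Integration along the fibres gives $\Omega=2F\chi\w\eta$, that is,
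\begin{equation}\label{eq:semiflat}
2\,\om_\Sigma\w\eta=e^{\vph_\infty}\Omega .
\end{equation}
In particular the density of $\Omega$ is $e^{\phi(w)}$ with $\ddc\phi=\chi$, and that of $f_*\Omega$ is a constant times $e^{\phi}\Imag\tau$. Taking $-\ddc\log$ of \eqref{eq:base} now yields \eqref{eq:tKE}.

\subsection{Example}
Let $\beta$ be a smooth $(1,0)$-form on $X$ with $\partial\bar\partial\beta\neq0$. For small $\vep>0$, the metric $\om_K+\vep(\bar\partial\beta+\partial\bar\beta)$ is Gauduchon and not closed, and the flow starting there converges to the Song--Tian metric. If instead $\om_0=e^h\om_K$ with $h$ a non-constant smooth function on $\Sigma$, then $\ddc\log A=\ddc h\neq0$. By \eqref{eq:tKE}, the limit metric is then a different one.

\subsection{Bounds for the volume form}
Put $\theta_t=\frac12(\chi+e^{-t}\om_K)$. This is a K\"ahler form, decreasing in $t$, and $\theta_t\le\hat\om_t$ for $t\ge1$.

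\begin{lem}\label{lem:aux}
Fix $b>2$. For every $t\ge1$ and every smooth $h\ge0$ with $\|h\|_{L^b(\Omega)}\le1$, there is a smooth function $v$ on $X$ such that
\[
|v|\le C,\qquad \theta_t+\ddc v>0,\qquad (\theta_t+\ddc v)^2\ge c\,e^{-t}(1+h^2)\,\Omega .
\]
The constants do not depend on $t$ or $h$.
\end{lem}

\begin{proof}
The probability density $g=(1+h^2)/\int_X(1+h^2)\Omega$ is bounded in $L^{b/2}(\Omega)$. By Yau's theorem we can solve $(\theta_t+\ddc v)^2=(\int_X\theta_t^2)\,g\,\Omega$ with $\sup_Xv=0$. The theorem of Eyssidieux--Guedj--Zeriahi \cite{EGZ08} and Demailly--Pali \cite{DP10} bounds $\|v\|_{L^\infty}$ for this collapsing family in terms of $\|g\|_{L^{b/2}}$, independently of $t$. Finally, $\int_X\theta_t^2\ge\frac12e^{-t}\int_X\chi\w\om_K$.
\end{proof}

The following estimates are proved much as in the K\"ahler case.

\begin{prop}\label{prop:volume}
For all $t\ge0$ we have $|\vph|\le C$ and $c\,e^{-t}\Omega\le\om_t^2\le Ce^{-t}\Omega$.
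\end{prop}

\begin{proof}
Since $\chi^2=0$, we have $e^t\hat\om_t^2\le C\Omega$. The maximum principle applied to \eqref{eq:scalar} gives $\vph\le C$.

For the lower bound, fix an integer $k\ge1$. Let $v$ be given by Lemma \ref{lem:aux} at time $k+1$, with $h=0$. Let $t\in[k,k+1]$. At a spatial minimum of $\vph-v$ we have $\om_t\ge\theta_{k+1}+\ddc v$, hence $(\partial_t+1)(\vph-v)\ge-C$. As $|v|\le C$, it follows that
\[
\min_X\vph(t)\ge e^{k-t}\min_X\vph(k)-C\qquad\text{for }t\in[k,k+1],
\]
with $C$ independent of $k$. Induction on $k$ gives $\vph\ge-C$.

Let $R=\tr_{\om_t}\Ric(\om_t)$. From \eqref{eq:flow} we get $\partial_t\log\det\om_t=-R-2$, hence $\partial_t\Ric(\om_t)=\ddc R$, and
\[
(\partial_t-\Delta_{\om_t})R=|\Ric(\om_t)|^2+R\ge\tfrac12R^2+R .
\]
Thus $R\ge-C$. The function $\ell=\dot\vph+\vph$ therefore satisfies $\partial_t\ell=-R-1\le C$. On the other hand,
\[
\int_t^{t+1}e^{s-t}\ell(s)\,\dd s=e\,\vph(t+1)-\vph(t)
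\]
is bounded. For $s\in[t,t+1]$ we have $\ell(t+1)-C\le\ell(s)\le\ell(t)+C$. Hence $\ell(t)\ge-C$ and $\ell(t+1)\le C$ for all $t\geq 0$, and $\ell$ is bounded. The claim follows from \eqref{eq:scalar}.
\end{proof}

\section{Volumes of balls}\label{sec:balls}

We first work with one compact connected hermitian manifold $(M,\om)$ of dimension $n\ge2$. Let $\mu=\om^n/\int_M\om^n$ and $\Delta=\Delta_\om$. Let $\Theta\ge0$ be the smallest function on $M$ such that
\[
|\dd v\w\dc\om^{n-1}|\le\Theta\,|\dd v|_\om\,\om^n\qquad\text{for all real functions }v .
\]
Up to a dimensional constant, $\Theta$ is the norm of the torsion $1$-form.

\begin{defn}
A function $W$ on $M$ is \emph{$B$-dominated} if there is a smooth function $v$ with $|v|\le B$ and $W\le B+\Delta v$.
\end{defn}

\begin{thm}\label{thm:balls}
Let $b\ge2$ and $B\ge1$. Assume that
\begin{enumerate}
\item $-B\om^n\le\ddc\om^{n-1}\le B\om^n$;
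\item $\Theta^2$ is $B$-dominated;
\item every smooth $h\ge0$ with $\|h\|_{L^b(\mu)}\le1$ is $B$-dominated.
\end{enumerate}
Then for every $q>2b$ there is a constant $C=C(n,b,B,q)$ such that $\diam(M,\om)\le C$ and $\mu(\BB(x,r))\ge C^{-1}r^q$ for all $x\in M$ and $0<r\le1$.
\end{thm}

Before proving this, we check the hypotheses along the flow.

\begin{prop}\label{prop:check}
In Setup (S), for every $b>2$ there is a constant $B$ such that $(X,\om_t)$ satisfies the hypotheses of Theorem \ref{thm:balls} for all $t\ge1$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:volume}, the measure $\mu$ is uniformly comparable to $\Omega$. Together with \eqref{eq:torsion}, the same proposition gives $|\ddc\om_t|\le Ce^{-t}\Omega\le C\om_t^2$, which is (i).

Similarly, for any function $v$,
\[
|\dd v\w\dc\om_t|\le Ce^{-t}|\dd v|_{\om_0}\Omega\le C(\tr_{\om_0}\om_t)^{1/2}\,|\dd v|_{\om_t}\,\om_t^2 .
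\]
On a surface, $\tr_{\om_0}\om_t=(\om_t^2/\om_0^2)\tr_{\om_t}\om_0$. Hence
\[
\Theta^2\le C\tr_{\om_0}\om_t\le Ce^{-t}\tr_{\om_t}\om_0\le C\tr_{\om_t}\hat\om_t=C(2-\Delta\vph).
\]
Since $\vph$ is bounded, this is (ii).

For (iii), apply Lemma \ref{lem:aux} to a fixed small multiple of $h$. The resulting function $v$ is uniformly bounded, and the arithmetic-geometric mean inequality gives
\[
\Delta(v-\vph)\ge\tr_{\om_t}(\theta_t+\ddc v)-2\ge2\left(\frac{(\theta_t+\ddc v)^2}{\om_t^2}\right)^{1/2}-2\ge c\,h-2 .\qedhere
\]
\end{proof}

Given $q>4$, choose $b\in(2,q/2)$. Theorem \ref{thm:A} then follows from Theorem \ref{thm:balls} and Proposition \ref{prop:check} for $t\ge1$, and from compactness for $t\le1$.

\subsection{Proof of Theorem \ref{thm:balls}}
In this subsection constants depend only on $n,b,B,q$. The adjoint of $\Delta$ in $L^2(\mu)$ is
\[
\Delta^*G=\frac{n\,\ddc(G\om^{n-1})}{\om^n}.
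\]
The elliptic operator $1-\Delta$ has index zero and is injective by the maximum principle. So it is bijective on smooth functions, and so is $1-\Delta^*$. Fix a smooth function $g\ge0$ with $\int g\,\dd\mu=1$, and let $G$ solve
\begin{equation}\label{eq:G}
G-\Delta^*G=g .
\end{equation}
We regard $G$ as a Gauduchon factor with source $g$; the usual Gauduchon factor is the case $G=g$.

Integrating \eqref{eq:G} gives $\int G\,\dd\mu=1$. If $k\ge0$ is smooth and $v-\Delta v=k$, then $v\ge0$, and therefore $\int Gk\,\dd\mu=\int gv\,\dd\mu\ge0$. Thus $G\ge0$.

If $W\le B+\Delta v$ with $|v|\le B$, then
\[
\int GW\,\dd\mu\le B+\int v\,(G-g)\,\dd\mu\le3B .
\]
Put $a=b/(b-1)$. Hypotheses (ii) and (iii), with the duality between $L^a$ and $L^b$, now give
\begin{equation}\label{eq:Gint}
\int G\,\Theta^2\,\dd\mu\le3B,\qquad \|G\|_{L^a(\mu)}\le3B .
\end{equation}

The gradient of $G$ is controlled by the following identity. For $G=g$ it is \cite[Lemma 2.4]{Pan22}.

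\begin{lem}\label{lem:identity}
Let $\Phi,\Psi$ be $C^1$ functions on $[0,\infty)$ with $\Psi'(x)=x\Phi'(x)$. Then
\[
\int\Phi'(G)\,|\dd G|^2_\om\,\dd\mu=\int\Phi(G)\,(g-G)\,\dd\mu+n\int\Psi(G)\,\frac{\ddc\om^{n-1}}{\om^n}\,\dd\mu .
\]
\end{lem}

\begin{proof}
Two integrations by parts give
\begin{align*}
\int_M\Phi(G)\,\ddc(G\om^{n-1})
&=-\int_M\Phi'(G)\,\dd G\w\dc G\w\om^{n-1}-\int_M\dd\Psi(G)\w\dc\om^{n-1}\\
&=-\int_M\Phi'(G)\,\dd G\w\dc G\w\om^{n-1}+\int_M\Psi(G)\,\ddc\om^{n-1}.
\end{align*}
By \eqref{eq:G}, the left-hand side equals $\frac1n\int_M\Phi(G)(G-g)\,\om^n$.
\end{proof}

Let $\gamma=(1-2b/q)/(b-1)$. Then $0<\gamma<1$ and $1-(1+\gamma)/a=2/q$. Take $\Phi(x)=1-(1+x)^{-\gamma}$, and let $\Psi(0)=0$. We have $0\le\Phi\le1$ and $0\le\Psi(x)\le x$. Lemma \ref{lem:identity} and hypothesis (i) yield
\begin{equation}\label{eq:Ggrad}
\gamma\int\frac{|\dd G|_\om^2}{(1+G)^{1+\gamma}}\,\dd\mu\le1+nB .
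\end{equation}

Let $E\subset M$ be measurable. By \eqref{eq:Gint}, \eqref{eq:Ggrad} and H\"older's inequality,
\begin{align*}
\int_EG\,\dd\mu&\le C\mu(E)^{1/b},\\
\int_EG\,\Theta\,\dd\mu&\le C\Big(\int_EG\,\dd\mu\Big)^{1/2}\le C\mu(E)^{1/(2b)},\\
\int_E|\dd G|_\om\,\dd\mu&\le C\Big(\int_E(1+G)^{1+\gamma}\,\dd\mu\Big)^{1/2}\le C\mu(E)^{1/q}.
\end{align*}
Since $\mu(E)\le1$ and $q>2b$, all three integrals are at most $C\mu(E)^{1/q}$.

Now take $E=\BB(x,r)$ and $v=\max\{r-d(x,\cdot),0\}$. This function is Lipschitz, with $0\le v\le1$ and $|\dd v|_\om\le1$. Both $v$ and $\dd v$ vanish almost everywhere outside $E$. Multiplying \eqref{eq:G} by $v$ and integrating by parts once, we obtain
\begin{align*}
\int vg\,\dd\mu
&=\int vG\,\dd\mu+n\int\frac{\dd v\w\dc G\w\om^{n-1}+G\,\dd v\w\dc\om^{n-1}}{\om^n}\,\dd\mu\\
&\le\int_E\big(G+|\dd G|_\om+nG\,\Theta\big)\,\dd\mu\ \le\ C\mu(E)^{1/q}.
\end{align*}
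The constant does not depend on $g$. Letting $g\mu$ tend to the Dirac mass at $x$ gives $r=v(x)\le C\mu(\BB(x,r))^{1/q}$, which is the volume bound.

Finally, a minimizing geodesic of length greater than $2N$ contains the centres of $N$ disjoint unit balls. Each of them has measure at least $C^{-1}$, so $N\le C$. This bounds the diameter. \qed

\section{Convergence to the base}\label{sec:limit}

We first show that $\om_t$ is asymptotic to an explicit model on $X^\circ$. We then use Theorem \ref{thm:A} to cross the remaining fibres.

\subsection{The flow near the regular fibres}
On $X^\circ$ put
\[
\tilde\om_t=\om_\Sigma+e^{-t}\eta,\qquad u=\vph-\vph_\infty-e^{-t}\psi,
\]
so that $\om_t=\tilde\om_t+\ddc u$. By \eqref{eq:semiflat},
\[
e^t\tilde\om_t^2=e^{\vph_\infty}\Omega+e^{-t}\eta^2 .
\]
On a given compact subset of $X^\circ$, the form $\tilde\om_t$ is thus positive for large $t$. There \eqref{eq:scalar} becomes
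\begin{equation}\label{eq:u}
\dot u+u=\log\frac{(\tilde\om_t+\ddc u)^2}{\tilde\om_t^2}+\mathcal E,
\qquad
\mathcal E=\log\Big(1+\frac{e^{-t}\eta^2}{e^{\vph_\infty}\Omega}\Big).
\end{equation}

\begin{thm}\label{thm:regular}
For every compact $K\subset X^\circ$ and every $\vep>0$, we have $(1-\vep)\tilde\om_t\le\om_t\le(1+\vep)\tilde\om_t$ on $K$ for all large $t$.
\end{thm}

We begin with the potentials, using a barrier of the kind found in \cite{ST07,TWY18}.

\begin{lem}\label{lem:potential}
As $t\to\infty$, $u\to0$ uniformly on compact subsets of $X^\circ$.
\end{lem}

\begin{proof}
Choose $\sigma\le0$ on $\Sigma^\circ$ with $\ddc\sigma=-\chi$ and $\sigma\to-\infty$ at $P$. A suitable sum of Green functions has these properties. Let $N=\sup|\vph|+\sup|\vph_\infty|+1$. For small $\vep>0$, consider the compact set $K_\vep=\{\sigma\ge-N/\vep\}\subset X^\circ$.

By \eqref{eq:semiflat}, $\tr_{\tilde\om_t}\chi$ converges locally uniformly to $(Fe^{\vph_\infty})^{-1}$, which is bounded on $\Sigma^\circ$. So there are a constant $C_1$ independent of $\vep$ and a time $T=T(\vep)$ such that, on $K_\vep\times[T,\infty)$,
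\[
\tilde\om_t>0,\qquad \tr_{\tilde\om_t}\chi\le C_1,\qquad |u|\le N,\qquad|\mathcal E|\le\vep .
\]
Assume $\vep\le1/(2C_1)$, and put $H_\pm=\pm u+\vep\sigma$. Then $H_\pm\le0$ on $\partial K_\vep$, and $H_\pm\le N$ at time $T$.

At an interior spatial maximum of $H_\pm$ we have $\pm\ddc u\le\vep\chi$. Since $\chi^2=0$, we also have $(\tilde\om_t\pm\vep\chi)^2=(1\pm\vep\tr_{\tilde\om_t}\chi)\,\tilde\om_t^2$. Using \eqref{eq:u} and $\sigma\le0$, we get $(\partial_t+1)H_\pm\le C_2\vep$ at such a point, where $C_2=2C_1+1$. The maximum principle gives $H_\pm\le C_2\vep+Ne^{T-t}$ on $K_\vep$.

Any compact $K\subset X^\circ$ lies in $K_\vep$ for small $\vep$. Hence
\[
\limsup_{t\to\infty}\sup_K|u|\le\vep\big(C_2+\sup_K|\sigma|\big),
\]
and we let $\vep\to0$.
\end{proof}

To pass from potentials to metrics we use the following case of Wang's theorem. Let $U_r$ be the ball of radius $r$ in $\mathbb R^4$, and let $Q=U_1\times(-1,0]$.

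\begin{thm}[{\cite[Theorem 1.1]{Wang13}}]\label{thm:wang}
Let $\mathcal F(S,\lambda,x,s)$ be a continuous function of a real symmetric matrix $S$, a real number $\lambda$ and a point $(x,s)\in Q$. Assume that $\mathcal F$ is non-decreasing in $S$ and that $\mathcal F(0,0,x,s)=0$. Assume also that, for some $\Lambda\ge1$, it is of class $C^1$ on $\{|S|,|\lambda|<\Lambda^{-1}\}$ and satisfies there
\[
|\nabla\mathcal F|\le\Lambda,\qquad \nabla_S\mathcal F\ge\Lambda^{-1}\mathrm{Id},\qquad \nabla_S\mathcal F\text{ is $\Lambda$-Lipschitz}.
\]
Then there are $\vep_0,C>0$, depending only on $\Lambda$, such that every smooth solution of $\partial_sv=\mathcal F(D^2v,v,x,s)$ on $Q$ with $|v|\le\vep_0$ satisfies $\|v(\cdot,0)\|_{C^{2,1/2}(U_{1/4})}\le C$.
\end{thm}

It matters here that only first derivatives of $\mathcal F$ in $x$ enter. The second derivatives of our coefficients need not be bounded.

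\begin{proof}[Proof of Theorem \ref{thm:regular}]
Take a coordinate disc $D=\{|w|<2\}\subset\Sigma^\circ$. It suffices to prove the estimate over $\{|w|<1/8\}$.

\smallskip
\noindent\textbf{Step 1. Stretching the fibres.}
In the coordinates \eqref{eq:local}, write $z=x_1+x_2\tau(w)$ with $x_1,x_2$ real. The $(1,0)$-form
\[
\xi=\dd x_1+\tau\,\dd x_2=\dd z-x_2\tau'(w)\,\dd w
\]
descends to $f^{-1}(D)$, and $(\dd w,\xi)$ is a coframe. Since $\eta$ is flat on the fibres,
\[
\eta=a_0(w)\,\ii\,\xi\w\bar\xi+2\Real\big(a_1\,\ii\,\dd w\w\bar\xi\big)+a_2\,\ii\,\dd w\w\dd\bar w .
\]
Here $a_0>0$, and $a_1,a_2$ are smooth functions of $(w,x_1,x_2)$, periodic in $x_1$ and $x_2$.

For large $T$, define a local biholomorphism $\pi_T:U_1\to X$ by $\pi_T(w,z)=[w,e^{T/2}z]$. The set $\pi_T(U_{1/4})$ contains $f^{-1}(\{|w|<1/8\})$. The functions $x_j$ are real-linear in $z$, so $\pi_T$ multiplies $x_j$ and $\xi$ by $e^{T/2}$. For $s\in(-1,0]$, the form $\alpha_T=\pi_T^*\tilde\om_{T+s}$ is therefore
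\[
\alpha_T=\om_\Sigma+e^{-s}\Big(a_0\,\ii\,\xi\w\bar\xi+2e^{-T/2}\Real\big(\pi_T^*a_1\,\ii\,\dd w\w\bar\xi\big)+e^{-T}\pi_T^*a_2\,\ii\,\dd w\w\dd\bar w\Big).
\]
The functions $\pi_T^*a_1$ and $\pi_T^*a_2$ are bounded, and their first derivatives are $O(e^{T/2})$. Hence $\alpha_T$ is uniformly positive and uniformly bounded in $C^1(Q)$. In the same way, $\mathcal E_T=\pi_T^*\mathcal E(T+s)$ is $O(e^{-T})$, and its first derivatives on $Q$ are $O(e^{-T/2})$.

\smallskip
\noindent\textbf{Step 2. A small solution.}
Let $u_T=\pi_T^*u(T+s)$ and $\delta_T=\sup_Q|u_T|+e^{-T}$. By Lemma \ref{lem:potential}, $\delta_T\to0$. By Proposition \ref{prop:volume}, there is $N\geq1$ such that $\log(\om_t^2/\tilde\om_t^2)\ge-N$ over $\{|w|\le1\}$ for large $t$.

For a real symmetric matrix $S$, let $S'$ be the $(1,1)$-form obtained by applying $\ddc$ to the quadratic polynomial with Hessian $S$. Define
\[
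L_T(S,x,s)=\max\Big\{\log\frac{(\alpha_T+S')^2}{\alpha_T^2},\,-N\Big\}\quad\text{if }\alpha_T+S'>0,
\]
and $L_T=-N$ otherwise. This function is continuous and non-decreasing in $S$.

Equation \eqref{eq:u} contains the source term $\mathcal E$, which we absorb as follows. Fix a smooth function $\vartheta$ on $\mathbb R$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and set
\[
\mathcal F_T(S,\lambda,x,s)=L_T(S,x,s)-\lambda+(\mathcal E_T+2\delta_T)\,\vartheta(\lambda/\delta_T).
\]
The function $v_T=u_T+2\delta_T$ takes values in $[\delta_T,3\delta_T]$, so $\vartheta(v_T/\delta_T)=1$. By \eqref{eq:u}, it solves $\partial_sv_T=\mathcal F_T(D^2v_T,v_T,x,s)$.

We have $\mathcal F_T(0,0,x,s)=0$. The derivative $\partial_\lambda\mathcal F_T$ is bounded because $|\mathcal E_T|\le C\delta_T$. The remaining hypotheses of Theorem \ref{thm:wang} follow from Step 1, with $\Lambda$ independent of $T$.

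For large $T$, the function $v_T(\cdot,0)$ is thus bounded in $C^{2,1/2}(U_{1/4})$. It tends to zero uniformly, so by interpolation its Hessian does too. Hence $\pi_T^*(\om_T-\tilde\om_T)\to0$ uniformly on $U_{1/4}$. Since $\alpha_T$ is uniformly positive, this proves the theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Equation \eqref{eq:tKE}, assertion (i) and the Gauduchon case were established in Section \ref{sec:prelim}. Assertion (ii) follows from Theorem \ref{thm:regular}, since $\tilde\om_t\to\om_\Sigma$ locally uniformly on $X^\circ$. It remains to prove (iii).

For small $r>0$, let $D_y=\{|w|<r\}$ be coordinate discs around the points $y\in P$, with disjoint closures. Put
\[
N_y=f^{-1}(\overline{D_y}),\qquad K_r=X\setminus\bigcup_{y\in P}f^{-1}(D_y).
\]
Below, $\delta(r)$ denotes various quantities which are independent of $t$ and tend to $0$ with $r$. The symbol $o(1)$ denotes quantities which tend to $0$ as $t\to\infty$ for fixed $r$, uniformly in the points considered. By Section \ref{sec:prelim}, the $d_\Sigma$-diameter of $\overline{D_y}$ and the $\om_\Sigma$-length of $\partial D_y$ are at most $\delta(r)$.

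We record two consequences of Theorem \ref{thm:regular}. First, $\eta$ is positive on the fibres, so $\eta\ge-C(r)\,\om_\Sigma$ on $K_r$. Hence
\begin{equation}\label{eq:schwarz}
\om_t\ge(1-o(1))\,\om_\Sigma\qquad\text{on }K_r .
\end{equation}
Second, let $x,x'\in K_r$, and suppose that a path in $f(K_r)$ of $\om_\Sigma$-length $l\le\diam(\Sigma,d_\Sigma)+1$ joins $f(x)$ to $f(x')$. Lift it from $x$, orthogonally to the fibres for $\om_0$, and continue to $x'$ inside the last fibre. We can arrange that the resulting path has $\om_0$-length at most $C(r)$. As $\om_t\to\om_\Sigma$ uniformly on $K_r$, we get
\begin{equation}\label{eq:lift}
d_t(x,x')\le l+o(1).
\end{equation}

\smallskip
\noindent\textbf{Part 1. The sets $N_y$ are small.}
Let $x\in N_y$, and let $\varrho=\min\{1,d_t(x,\partial N_y)\}$. Then $\BB_t(x,\varrho)\subset N_y$. Theorem \ref{thm:A} with $q=5$ and Proposition \ref{prop:volume} give
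\[
\varrho^5\le C\,\frac{\Vol_{\om_t}N_y}{\Vol_{\om_t}X}\le C\int_{N_y}\Omega\le\delta(r).
\]
So for small $r$, every point of $N_y$ lies within distance $\delta(r)$ of $\partial N_y=f^{-1}(\partial D_y)$. Applying \eqref{eq:lift} to arcs of $\partial D_y$, we conclude that
\begin{equation}\label{eq:small}
\diam(N_y,d_t)\le\delta(r)+o(1).
\end{equation}

\smallskip
\noindent\textbf{Part 2. Upper bound for distances.}
Let $x,x'\in K_r$. Join their images by a path in $\Sigma^\circ$ of length at most $d_\Sigma(f(x),f(x'))+r$. For each $y\in P$ in turn, replace the portion between the first and the last visit to $\overline{D_y}$ by an arc of $\partial D_y$. The new path lies in $f(K_r)$, and its length has grown by at most $\delta(r)$. By \eqref{eq:lift},
\[
d_t(x,x')\le d_\Sigma(f(x),f(x'))+\delta(r)+o(1).
\]
By \eqref{eq:small}, an inequality of the same form holds for all $x,x'\in X$.

\smallskip
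\noindent\textbf{Part 3. Lower bound for distances.}
Let $x,x'\in X$, and follow a minimizing geodesic of $\om_t$ from $x$ to $x'$. Whenever it meets some $N_y$, skip to its last point in that $N_y$. There is at most one skip for each $y\in P$, and each one moves the image in $\Sigma$ by at most $\delta(r)$. The remaining arcs lie in $K_r$, where \eqref{eq:schwarz} applies. Since the diameter is bounded,
\[
d_\Sigma(f(x),f(x'))\le(1+o(1))\,d_t(x,x')+\delta(r)\le d_t(x,x')+\delta(r)+o(1).
\]

Letting $t\to\infty$ and then $r\to0$ in Parts 2 and 3 proves the uniform convergence in (iii). As $f$ is surjective, Gromov--Hausdorff convergence follows. \qed

\end{document}
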